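# The Goldbach equation with a small coefficient, and divisor correlations for all shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every large $N$, we prove the Hardy–Littlewood asymptotic formula for $p+ap'=N$ for almost all coefficients $a$ of size a large power of $\log N$. We prove the prime tuples conjecture in the same sense. We evaluate $\sum_{n\le x}d_k(n)d_l(n+h)$ for all $k,l$ and all $1\le h\le x$, as well as $\sum d_k(n)d_l(N-n)$, obtaining more than half of the conjectured main terms. We also show that $\sum\lambda(n)\lambda(N-n)=o(N)$.

## 1. Introduction

Lau [La] studies $\sum d_k(n)d(n+h)$. His motivation is Linnik's identity, which reduces the counting of prime pairs to the sums $\sum d_k(n)d_l(n+h)$ for all $k$ and $l$. This paper addresses those two underlying problems.

### 1.1 Previous results

Chen [C] proved that every large even $N$ is $p+ap'$ with $a$ equal to $1$ or a prime. Li and Liu [LL] showed that one may take $a\le p'^{\,0.9}$, and the exponent has since been lowered to about $0.7$ (see [G]). The Hardy–Littlewood asymptotic is known after averaging the shift over a range of polynomial length, such as $x^{8/33+\varepsilon}$ [MRT].

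There was major progress in 2026 for a *fixed* shift.

- OpenAI [O1] proved the Poisson–Dirichlet law for $p-1$ by means of a new Type II estimate, which was developed in [LWW] and [HLWW].
- Lichtman [Li] proved $\sum_{n\le x}\mu(n)\mu(n+1)\ll x(\log x)^{-1+\varepsilon}$.
- The preprint [X] treats primes in a fixed residue class to almost all large moduli.
- Walsh [W] found the leading term of $\sum d_k(n)d_l(n+h)$, with error $x(\log x)^{k+l-2-\eta}$ for some $\eta>0$ in the smoothed sum. He suggested, without proof, that one could reach $|h|\ll x^{1-\varepsilon}$ and the exponent $\max(k,l)-2+\varepsilon$.

Problems of Goldbach type, where the shift is as large as the variables, are not covered by these results.

### 1.2 New results

We write $a\sim A$ for $A<a\le 2A$. If a product of $m+1$ linear forms has $\nu_p$ roots modulo $p$, its singular series is $\mathfrak S=\prod_p(1-\nu_p/p)(1-1/p)^{-m-1}$.

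**Theorem 1.** *Fix $\varepsilon,\eta,B>0$ and $m\ge1$. There is $C$ such that the following holds for all large $N$ and*
$$(\log N)^C\le A\le \exp\big((\log N)^{1/2-\varepsilon}\big).$$

*(a) For all but a proportion $\eta$ of the $a\sim A$ coprime to $N$,*
$$\sum_n\Lambda(n)\Lambda(N-an)=\frac Na\Big(\mathfrak S+O\big((\log N)^{-B}\big)\Big).$$

*(b) Let $0<|h_i|\le N$. For all but a proportion $\eta$ of the tuples $(a_1,\dots,a_m)$ with $a_i\sim A$ and $(a_i,h_i)=1$,*
$$\sum_{n\le N}\Lambda(n)\prod_{i\le m}\Lambda(a_in+h_i)=N\Big(\mathfrak S+O\big((\log N)^{-B}\big)\Big).$$

*In each case $\mathfrak S$ is the singular series of the forms in the sum.*

**Corollary 2.** *There are absolute constants $C$ and $k_0$ with the following properties. Every large integer $N$ is $p+ap'$ with $p,p'$ prime and $1\le a\le(\log N)^C$. For each fixed $k\ge k_0$, every large even $N$ is the sum of a prime and a product of exactly $k$ primes.*

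The conjectured density in the additive divisor problem is the following polynomial of degree $k+l-2$:
$$P_h(X,Y)=\operatorname*{Res}_{u=0}\operatorname*{Res}_{v=0}\ \zeta(1+u)^k\zeta(1+v)^le^{uX+vY}\prod_p\sigma_p(u,v),$$
where
$$\sigma_p=\frac{(1-p^{-1-u})^k(1-p^{-1-v})^l}{(1-1/p)^2}\int_{\mathbb Z_p}d_k(p^{v_p(n)})\,d_l(p^{v_p(n+h)})\,|n|_p^u\,|n+h|_p^v\,dn .$$

**Theorem 3.** *Fix $k,l\ge2$ and $\varepsilon>0$. Uniformly for $1\le h\le x$,*
$$\sum_{n\le x}d_k(n)d_l(n+h)=\int_0^xP_h(\log t,\log(t+h))\,dt+O\big(x(\log x)^{\frac{k+l}2-2+\varepsilon}\big).$$
*Moreover,*
$$\sum_{n<N}d_k(n)d_l(N-n)=\int_0^NP_N(\log t,\log(N-t))\,dt+O\big(N(\log N)^{\frac{k+l}2-2+\varepsilon}\big).$$
*If both divisor functions are replaced by the Möbius function $\mu$, or both by the Liouville function $\lambda$, the two sums are $O(x(\log x)^{-1+\varepsilon})$ and $O(N(\log N)^{-1+\varepsilon})$.*

For $k=l=3$ this gives the top three of the five main terms. The last assertion proves the conjecture of Corrádi and Kátai [CK] that $\sum_{n<N}\lambda(n)\lambda(N-n)=o(N)$. To our knowledge, Theorems 1 and 3 and Corollary 2 are new. We do not reach any prescribed coefficient, such as $a=1$, nor the terms of $P_h$ of degree at most $(k+l)/2-2$.

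### 1.3 Method and credits

Everything follows from one variance estimate, Theorem 4. Its framework comes from [O1]: a determinant graph, padding by auxiliary primes, a split into major and minor arcs, and comparison with random lines through a high trace. See also the account in [Li]. That framework builds on Helfgott–Radziwiłł [HR] and Pilatte [P].

We add two ideas.

1. We replace the analysis of paths by the matrix Chernoff inequality. This gives a short proof that allows arbitrary weights on multipliers of typical shape, as Theorem 1 requires.
2. The graph preserves a lattice of index $|h|$. Working inside this lattice makes the argument uniform for $|h|\le x$.

The major arcs are treated in the manner of Matomäki–Radziwiłł [MR]. In §8 we use Walsh's model for $d_k$ and Lichtman's device of splitting both variables into typical and atypical integers.

The only result from 2026 that we use as an input is the following.

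**Zero-free half-plane** (OpenAI [O2]). *No Dirichlet $L$-function has a zero with $\Re s>7/8$.*

## 2. The main estimate

Let $x$ be large, $L=\log x$ and $0<|h|\le x$. Fix $0<\varepsilon<1/10$ and put
$$z=\exp(L^{1/2-\varepsilon/2}),\qquad V=\prod_{p\le z}(1-1/p).$$
An integer is *smooth* if all its prime factors are at most $z$, and *rough* if none is. Let $\mathbf 1_z$ be the indicator of the rough integers, and let $s(n)$ be the largest smooth divisor of $n$. Arithmetic functions vanish off the positive integers, and $\mathrm e(t)=e^{2\pi it}$.

A sequence is *divisor-bounded* if it is $\ll(\tau(n)L)^{O(1)}$. In §§2–6, exponents $O(1)$ depend only on $k$. Other implied constants may also depend on $\varepsilon$ and on the parameter $r$ below, but never on $h$, $j$ or $y$. In exponents, $c$ denotes a positive constant that may change from line to line.

Put $\zeta_z(s)=\zeta(s)\prod_{p\le z}(1-p^{-s})$ and
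$$\rho_k(t)=V^{-1}\operatorname*{Res}_{u=0}\zeta_z(1+u)^ke^{ut}.$$
Integration over $|u|=1/L$ gives $\rho_k(t)\ll(VL)^{k-1}$ for $|t|\le2L$. Define
$$E_\Lambda=\mathbf 1_z\cdot(\Lambda-1/V),\qquad E_\mu=\mathbf 1_z\cdot\mu,\qquad E_k=\mathbf 1_z\cdot(d_k-\rho_k\circ\log).$$

Let $\Delta,P_1,\dots,P_r$ be powers of $2$, and put $P=P_1\cdots P_r$ and $A=\Delta P$. Let $\mathcal A$ be the set of squarefree integers coprime to $h$ of the form $a=d\mathbf p$, where

- $d\sim\Delta$ is a product of $j$ primes exceeding $y$, and
- $\mathbf p=p_1\cdots p_r$ with primes $p_i\sim P_i$.

**Theorem 4.** *For each $k\ge1$ there are integers $C_1,G$ with the following property. Fix $r\ge1$ and suppose that*
$$y\ge L^{C_1},\qquad j\ge r+3,\qquad P_i\ge\Delta^G,\qquad A\le\exp(L^{1/2-\varepsilon}).$$
*Let $f=\xi*E$, where $E\in\{E_\Lambda,E_\mu,E_k\}$ and $\xi$ is supported on smooth integers with $|\xi|\le d_k$. Then for all $|\gamma_a|\le1$,*
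$$\mathcal V(f):=\sum_{|q|\le2x/A}\Big|\sum_{a\in\mathcal A}\gamma_af(aq+h)\Big|^2\ll Ax\,L^{C_1}\big(y^{-1}+L^{2r-\varepsilon j/3}\big).$$

We take $C_1$ and $G$ large, and put $\gamma_a=0$ for $a\notin\mathcal A$. We may assume $\mathcal A\ne\emptyset$, so that $2\Delta\ge y^j$. Hence $\Delta$ exceeds $y$, $L^j$ and any quantity $O(1)^jL^{O(1)}$. Also $A=z^{o(1)}$.

We use four standard facts.

**(F1)** (Shiu [S].) For $x^{1/2}\le X\le x^2$ and $a\le z$,
$$\sum_{u\le X,\ u\equiv b\ (a)}\tau(u)^C\ll\tau((a,b))^CL^{O_C(1)}X/a.$$

**(F2)** ([HT, Theorem 07].) The proportion of $n\le X$ with $s(n)>Z$ is $\ll\exp(-c\log Z/\log z)$.

**(F3)** For $i=1,2$ let $\phi_i(q)=a_iq+h_i$ with $a_i\neq0$ and $(a_i,h_i)=1$. Put $\mathbf s_i=\prod_{p\le z}p^{v_p(\phi_i(q_p))}$, where the $q_p\in\mathbb Z_p$ are independent and Haar distributed. Let $\xi_1,\xi_2$ be divisor-bounded and supported on $[1,x^{1/100}]$. If $w$ is rough and both $\phi_i\ge1$ on an interval $I$, then
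$$\sum_{\substack{q\in I\\ q\equiv b\ (w)}}\xi_1(s(\phi_1(q)))\,\xi_2(s(\phi_2(q)))=\frac{|I|}w\big(\mathbb E\,\xi_1(\mathbf s_1)\xi_2(\mathbf s_2)+O(z^{-c})\big)+O(x^{1/10}).$$

To see this, prescribe the two smooth parts $s_1,s_2$. This puts $q$ in at most one class modulo $w[s_1,s_2]$. Within that class it removes either at most two classes, or all classes, modulo each $p\le z$. Apply the fundamental lemma of the sieve with level $x^{1/20}$, and sum using $\mathbb P(\mathbf s_i=s)\le1/s$.

**(F4)** The zero-free half-plane and Littlewood's argument [Ti, §14.2] give $\log L(s,\chi)\ll L^{1/4}$ for $\Re s\ge0.98$, whenever the modulus and $|\Im s|$ are at most $x^5$. For principal $\chi$, replace $L(s,\chi)$ here by $L(s,\chi)(s-1)/s$.

## 3. Reduction to a determinant equation

### 3.1 Decomposition

Put $\delta=1/(1000k)$. Let $\pi_0$ be the indicator of the primes $p\sim x^\delta$, scaled so that $\sum\pi_0(n)/n=1$. Put $\Theta=\mathbf 1_z-\pi_0*\mathbf 1_z$.

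**Lemma 5.** *Let $F\in\{E_\Lambda,E_\mu,E_k,\Theta\}$, and let $I\subset(Y,2Y]$ be an interval with $x^{2\delta}\le Y\le x^2$. If $\chi$ has modulus at most $x^2$ and $|t|\le x^2$, then*
$$\sum_{n\in I}F(n)\chi(n)n^{-1-it}\ll z^{-c}.$$
*If the modulus is smooth, the sum is $\ll e^{-c\sqrt L}$.*

*Proof.* If $\chi$ is principal, replace it by $1$. Since $F$ is supported on rough integers, this costs $L^{O(1)}/z$, and it costs nothing if the modulus is smooth.

Put $\mathcal L(s)=\sum\mathbf 1_z(n)\chi(n)n^{-s}$. The Dirichlet series of $F\chi$ is one of
$$-\frac{\mathcal L'}{\mathcal L}-\frac{\mathcal L}V,\qquad\frac1{\mathcal L},\qquad\mathcal L^k-\rho_k\Big(-\frac d{ds}\Big)\mathcal L,\qquad\Big(1-\sum\frac{\pi_0(n)\chi(n)}{n^s}\Big)\mathcal L.$$
For $\chi=1$ the poles at $s=1$ cancel, by the definitions of $V$, $\rho_k$ and $\pi_0$. So each series is holomorphic for $\Re s>7/8$.

For $\Re s\ge1-L^{-1/2}$ the Euler factors at $p\le z$ contribute $L^{O(1)}$. By (F4), each series is therefore $\ll\exp(\delta\sqrt L+O(L^{1/4}))$ in this region for $|\Im s|\le x^4$. In Perron's formula, moving to the line $1-L^{-1/2}$ gains a factor $Y^{-1/\sqrt L}\le e^{-2\delta\sqrt L}$. ∎

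A *Type I* function is one of the form $\mathbf 1_z(n)\sum_{w\mid n}\Pi_w(\log n)$. Here $w\le x^{1/100}$ is rough, and the $\Pi_w$ are polynomials of bounded degree with divisor-bounded coefficients.

A *Type II* function is a convolution $\alpha*\beta$ of divisor-bounded sequences supported on rough integers exceeding $x^\delta$, one of which is a function from Lemma 5 restricted to $n>x^{2\delta}$.

We claim that, for $n>x^{1/2}$, $E$ is a Type I function plus $O(1)$ Type II functions. Put $Y=x^{2\delta}$. For $E_\Lambda$ and $E_\mu$, multiply Vaughan's identities
$$\Lambda=\mu_{\le Y}*\log-\mu_{\le Y}*\Lambda_{\le Y}*1+\mu_{>Y}*(\Lambda_{>Y}*1),$$
$$\mu=-\mu_{\le Y}*\mu_{\le Y}*1+\mu_{>Y}*(\mu_{>Y}*1),$$
valid for $n>Y$, by the completely multiplicative function $\mathbf 1_z$.

For $E_k$, let $\pi_k$ have Dirichlet series $1-(1-\sum\pi_0(n)n^{-s})^k$. It is supported on $(x^\delta,(2x^\delta)^k]$, and
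$$\mathbf 1_zd_k=\Theta^{*k}+\pi_k*E_k+\pi_k*(\mathbf 1_z\cdot\rho_k\circ\log).$$
For $n>x^{1/2}$ the second term is Type II and the third is Type I. In the first term, split each factor at $Y$. Terms with at least two long factors are Type II. For $n>x^{1/2}$ the remaining terms sum to $k\,\Theta_{\le Y}^{*(k-1)}*\Theta$, which is Type I. This proves the claim.

The functional $\mathcal V^{1/2}$ is a seminorm, and $\mathcal V(g)\ll A^2\sum_{u\ll x}|g(u)|^2$. We may therefore ignore any divisor-bounded function supported on $O(xz^{-c})$ of the integers $u\ll x$. In particular, using (F2), we may assume that $\xi$ is supported on $[1,x^{1/100}]$ and that the decomposition holds for all $n$.

### 3.2 The Type I part

Let $F$ be the Type I part of $E$, and put $\varrho(t)=\sum_w\Pi_w(t)/w$. For $x^{1/2}\le X\le x$, Lemma 5 applied to $E$ and to the Type II parts gives $\sum_{n\sim X}F(n)/n\ll z^{-c}$. By the fundamental lemma, this sum equals
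$$V\int_{\log X}^{\log2X}\varrho(t)\,dt+O(z^{-c}).$$
Since $\varrho$ has bounded degree, all its coefficients are $O(z^{-c})$.

Put $g=\xi*F$. For $a\ne a'$, expand $\sum_qg(aq+h)\overline{g(a'q+h)}$ as a sum over $w,w'$. A common prime factor $p>z$ of the two arguments divides both $q$ and $h$. Hence the pairs with $(w,w')>1$ contribute $O(xz^{-c})$.

To the other pairs apply (F3) and partial summation. Restoring the pairs with $(w,w')>1$ in the main term costs $O(xz^{-c})$. We obtain
$$\int\mathbb E\Big[\xi(\mathbf s_1)\overline{\xi(\mathbf s_2)}\,\varrho\Big(\log\frac{aq+h}{\mathbf s_1}\Big)\overline{\varrho\Big(\log\frac{a'q+h}{\mathbf s_2}\Big)}\Big]dq+O(xz^{-c})\ll xz^{-c}.$$
The terms $a=a'$ contribute $xL^{O(1)}$ in total, by (F1). Thus $\mathcal V(\xi*F)\ll xL^{O(1)}$, which suffices because $A\ge y$.

### 3.3 The Type II part

Split $\xi,\alpha,\beta$ dyadically, and remove from $\alpha$ and $\beta$ the integers not coprime to $h$. The removal can be ignored, and it preserves the bound $z^{-c}$ of Lemma 5.

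From now on $f=\xi*\alpha*\beta$ is one of the resulting $O(L^3)$ pieces, where $\beta$ is the longer of $\alpha$ and $\beta$. Then $\alpha_1=\xi*\alpha$ is supported on some $(M,4M]$, and $\beta$ on some $(N,2N]$, with $MN\ll x$. If $MN<x/\Delta$, then Cauchy–Schwarz and (F1) give $\mathcal V(f)\ll AxL^{O(1)}/\Delta$. So we may assume
$$x/\Delta\le MN\ll x,\qquad x^\delta\ll M\ll x^{0.51},\qquad N\ge x^{0.49}.$$

Extend the sum defining $\mathcal V(f)$ to all $q\in\mathbb Z$, and expand the square. There are $O(A^2/y)$ pairs with $(a,a')>1$. By (F1) they contribute $\ll AxL^{O(1)}/y$. For coprime $a,a'$, the pairs $(u,u')=(a'q+h,\,aq+h)$ are exactly the integer solutions of
$$au-a'u'=h(a-a').$$

Colour the primes independently and uniformly with $2r$ colours. Let $\mathcal T_i$ and $\mathcal T_i'$ be the sets of primes $p\sim P_i$, $p\nmid h$, of colours $i$ and $r+i$. Let $\mathcal T=\mathcal T_1\cdots\mathcal T_r$ and $\mathcal T'=\mathcal T_1'\cdots\mathcal T_r'$ be the product sets. The probability that $\mathbf p\in\mathcal T$ and $\mathbf p'\in\mathcal T'$ is zero if $(\mathbf p,\mathbf p')>1$. Otherwise it is a constant $\gg1$ independent of $\mathbf p,\mathbf p'$.

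It therefore suffices to fix a colouring and bound $\mathcal S(\mathbf 1_{\{0\}})$, where
$$\mathcal S(\mathsf k)=\sum_{\substack{a=d\mathbf p,\ a'=d'\mathbf p'\\(d,d')=1,\ \mathbf p\in\mathcal T,\ \mathbf p'\in\mathcal T'}}\overline{\gamma_a}\gamma_{a'}\sum_{u,u'}f(u)\overline{f(u')}\ \mathsf k\Big(\frac{au-a'u'}h-a+a'\Big).$$
Kernels $\mathsf k$ vanish off $\mathbb Z$. For such $a,a'$, any integer $t$ and any divisor-bounded $g$, Cauchy–Schwarz and (F1) give
$$\sum_{\substack{u,u'\ll x\\au-a'u'=ht}}|g(u)g(u')|\ll\Delta x/A.\tag{3.1}$$

Put $Q=\Delta^4$ and $H=A/Q^2$. With $c_q$ the Ramanujan sum, define
$$\kappa(n)=\frac1H\Big(1-\frac{|n|}H\Big)_+\sum_{q\le Q}c_q(n),\qquad\nu=\mathbf 1_{\{0\}}-\kappa.$$
Then $\|\kappa\|_\infty\le\Delta^{16}/A$ and $\|\kappa\|_1\le\Delta^8$.

The Fourier transform $\hat\kappa(\theta)=\sum\kappa(n)\mathrm e(-n\theta)$ is the sum of the translates of $|H^{-1}\sum_{n\le H}\mathrm e(n\theta)|^2$ by the reduced fractions $b/q$ with $q\le Q$. These fractions are $Q^{-2}$-separated. Hence
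$$\hat\nu\ll1\ \text{ everywhere},\qquad\hat\nu(\theta)\ll1/Q\ \text{ if }|\theta-b/q|\le Q/A\text{ with }q\le Q.\tag{3.2}$$

Theorem 4 now follows from the two bounds
$$\mathcal S(\nu)\ll Ax\big(L^{2r+O(1)-\varepsilon j/3}+\Delta^{-1}\big),\tag{3.3}$$
$$\mathcal S(\kappa)\ll Ax/\Delta.\tag{3.4}$$

## 4. A random matrix model

### 4.1 Padding

Let $\mathcal P$ be the set of primes in $(y,2\Delta]$ not dividing $h$, and put $K=\lceil L^\varepsilon\rceil$. For a power of two $D_0$, let $\mathcal D$ be the set of products $D\sim D_0$ of $K$ distinct primes of $\mathcal P$. Let $\mathcal W$ be the set of squarefree numbers $Dd$, where $D\in\mathcal D$ and $d\sim\Delta$ is a product of $j$ primes of $\mathcal P$.

**Lemma 6.** *One can choose $D_0$ so that $\mathcal D\ne\emptyset$,*
$$\#\mathcal W\le4L\Delta\,(K^{-1}\log L)^j\,\#\mathcal D,\tag{4.1}$$
*and, for any $2j$ primes of $\mathcal P$, at least half of the $D\in\mathcal D$ are divisible by none of them.*

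*Proof.* Let $e_i$ be the elementary symmetric functions of the numbers $1/p$, $p\in\mathcal P$. Since $2\Delta\ge y^4$, we have $1\le e_1\le\log L$. Also
$$(i+1)e_{i+1}\le e_1e_i,\qquad Ke_K\ge(e_1-K/y)e_{K-1}\ge e_{K-1}/2.$$
Products of $K$ primes of $\mathcal P$ occupy at most $L$ dyadic ranges, so some $D_0$ has $\#\mathcal D\ge D_0e_K/L$. Now $\#\mathcal W\le4D_0\Delta e_{K+j}$ gives (4.1). A given prime divides at most $2D_0e_{K-1}/y\le4KL\,\#\mathcal D/y$ elements of $\mathcal D$. Since $2j\le L$, the last claim follows. ∎

Put $U=D_0A$, so that $\log U\ll\sqrt L$. Put
$$\omega(d,d')=\frac{\#\mathcal D}{\#\{D\in\mathcal D:(D,dd')=1\}}\le2,\qquad\mathcal K=\binom{K+j}j\le(K+1)^j\le\Delta.$$
Call $W,W'\in\mathcal W$ *neighbours* if $D=(W,W')$ lies in $\mathcal D$ and both $d=W/D$ and $d'=W'/D$ are $\sim\Delta$. Each $W$ has at most $\mathcal K\Delta\le\Delta^2$ neighbours.

Let $\mathcal E(W)\subset\mathbb Z$ consist of all differences of two neighbours of $W$, together with all multiples of those $D\in\mathcal D$ that divide $W$.

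### 4.2 The model

Fix a norm on $\mathbb R^2$ whose unit ball has area $\asymp U$. Call $(v,W)$ *regular* if $v\in\mathbb Z^2$ is primitive, $\|v\|\le1$, and there is no nonzero $w\in\mathbb Z^2$ with
$$\|w\|\le P^{-3/4},\qquad\det(v,w)\in\mathcal E(W).$$

Consider the matrix with rows $(v,W,\mathbf p)$, $\mathbf p\in\mathcal T$, and columns $(v',W',\mathbf p')$, $\mathbf p'\in\mathcal T'$, where $(v,W)$ and $(v',W')$ are regular. An entry is zero unless $W=Dd$ and $W'=Dd'$ are neighbours, in which case it is
$$\omega(d,d')\,\overline{\gamma_{d\mathbf p}}\,\gamma_{d'\mathbf p'}\ \nu\Big(\frac{\det(v,v')}D-d\mathbf p+d'\mathbf p'\Big).\tag{4.2}$$
A lattice of index $i$ contains $O(1+U/i)$ primitive vectors of norm at most $1$. So the matrix has $U^{O(1)}$ rows and columns, each with $O(A^3)$ nonzero entries.

Suppose a line $\ell_p\subset\mathbb F_p^2$ through the origin is given for each prime in $\mathcal P$, $\mathcal T_i$ and $\mathcal T_i'$. A row or column $(v,W,\mathbf p)$ is *present* if $v\bmod p\in\ell_p$ for all $p\mid W\mathbf p$. Let $X$ be the submatrix of present rows and columns.

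**Proposition 7.** *Suppose the $\ell_p$ are independent, and that for all but at most $2L$ primes $\mathbb P(\ell_p=\ell)\le1/p$ for every line $\ell$. Then with probability at least $1-1/x$,*
$$\|X\|\le\mathcal B:=L^{2r+1}\mathcal K^{1/2}.$$

*Proof.* Condition on the lines $\ell_p$ with $p\in\mathcal P$. Let $Y$ be the submatrix obtained by imposing presence only at the primes dividing $W$ and $W'$.

Take a row of $Y$ and $D\in\mathcal D$ dividing $W$. The lattice
$$\Gamma=\{w:D\mid\det(v,w)\}=\{w:w\bmod p\in\ell_p\text{ for all }p\mid D\}$$
has index $D$ and does not depend on $v$. Its successive minima satisfy $\mu_1>P^{-3/4}$ by regularity, and $\mu_1\mu_2\asymp1/A$ by Minkowski's theorem. In a reduced basis, a vector of norm at most $\rho$ has coordinates $O(\rho/\mu_1)$ and $O(\rho/\mu_2)$. Therefore
$$\#\{w\in\Gamma:\|w\|\le\rho\}\ll1+\rho P^{3/4}+\rho^2A.\tag{4.3}$$

**Step 1: $\|Y\|\ll P$.** Fix neighbours $W,W'$, and absorb the $\gamma$'s into test vectors $F,F'$. Up to the factor $\omega$, the bilinear form of this block is
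$$\int_0^1\hat\nu(\theta)\sum_{v,v'\in\Gamma}F_\theta(v)F'_\theta(v')\,\mathrm e\big(\theta\det(v,v')/D\big)\,d\theta.$$
Here $F_\theta(v)=\sum_{\mathbf p}F(v,\mathbf p)\mathrm e(-\theta d\mathbf p)$, and $F'_\theta$ is defined similarly. Parseval's identity gives $\int\|F_\theta\|^2d\theta=\|F\|^2$, and likewise for $F'$.

In a reduced basis of $\Gamma$ we have $\det(v,v')/D=\pm(n_1n_2'-n_2n_1')$. The coordinates satisfy $|n_i|,|n_i'|\le U_i$, where $U_1U_2\asymp A$ and $U_1\ge U_2\gg P^{1/4}\ge Q$. So the matrix $(\mathrm e(\theta\det(v,v')/D))$ is a submatrix of a tensor product, and its norm is at most $\|(\mathrm e(\theta n_1n_2'))\|^2\ll A$.

Choose a reduced fraction $b/q$ with $q\le A/Q$ and $|\theta-b/q|\le Q/(qA)$. If $q>Q$, Vinogradov's bilinear estimate [IK, Ch. 13] improves the last bound to
$$\ll(A/q+U_1+U_2+q)L\ll AL/Q.$$
If $q\le Q$, then $\hat\nu(\theta)\ll1/Q$ by (3.2). So each block has norm $\ll AL/Q$. Summing over neighbours gives $\|Y\|\ll\Delta^2AL/Q\le P$.

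**Step 2: labelled submatrices.** The $i$-th *label* of $(v,W,\mathbf p)$ is the prime $p_i$ together with the line spanned by $v$ modulo $p_i$. Let $Y'$ be obtained from $Y$ by prescribing the row labels for $i\in I$ and the column labels for $i\in I'$, where $I,I'\subset\{1,\dots,r\}$. Put $P_I=\prod_{i\in I}P_i$. We claim that
$$\|Y'\|^2\ll\mathcal K\,\frac P{P_I}\,\frac P{P_{I'}}.\tag{4.4}$$

If $I=I'=\emptyset$, this is Step 1. Otherwise split $\nu=\mathbf 1_{\{0\}}-\kappa$. By Schur's test, the squared norm of each part is at most the product of its largest absolute row sum and its largest absolute column sum. We estimate row sums; columns are symmetric.

For the part $\kappa$, there are at most $\Delta^2$ choices of $W'$, then $O(P/P_{I'})$ of $\mathbf p'$, and then $O(A/P_{I'})$ of $v'$. The row sum is thus $\ll(P/P_{I'})\,\Delta^{18}/P_{I'}$. Since $P_IP_{I'}\ge\Delta^G$, this part satisfies (4.4).

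For the part $\mathbf 1_{\{0\}}$, fix a row. A nonzero entry requires
$$\det(v,v')=W\mathbf p-W'\mathbf p'.$$
If $p\mid d'\mathbf p'$, then $\det(v,v')\equiv W\mathbf p\not\equiv0\pmod p$. Hence the line spanned by $v'$ modulo $p$ determines $v'$ modulo $p$.

Suppose first that $I'=\{1,\dots,r\}$. Two solutions give an integer vector $w=(v_1'-v_2')/\mathbf p'$ with $\|w\|\le2/P$ and $\det(v,w)=W_2'-W_1'$. Regularity forces $w=0$, and then $W_1'=W_2'$. So there is at most one solution.

For general $I'$, fix $W'$, and let $\mathbf p'_{I'}$ be the product of the prescribed primes. Two solutions give an integer vector
$$w=\frac{v_1'-v_2'}{d'\mathbf p'_{I'}}\in\Gamma,\qquad\|w\|\le\frac2{\Delta P_{I'}}.$$
Also $v'$ determines $\mathbf p'$. Apply (4.3) and sum over the at most $\mathcal K\Delta$ choices of $W'$. The row sum is
$$\ll\frac P{P_{I'}}\,\mathcal K\Big(\frac{\Delta P_{I'}}P+P^{-1/4}+\frac1{P_{I'}}\Big).$$

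Together these bounds show that the row sum is $\ll\mathcal KP$ if $I'=\emptyset$, and $\ll P/P_{I'}$ otherwise. At least one of $I,I'$ is nonempty, so (4.4) follows.

**Step 3: concentration.** The matrix Chernoff inequality [Tr, Theorem 1.1] implies the following. If $Z_p$ are independent positive semidefinite $n\times n$ matrices with $\|Z_p\|\le b$, and $t\ge6\|\sum\mathbb EZ_p\|$, then
$$\mathbb P\Big(\big\|\sum Z_p\big\|\ge t\Big)\le n2^{-t/b}.$$

Let $Z$ be a fixed submatrix of $Y$, and let $Z_{p,\ell}$ consist of its columns with $i$-th label $(p,\ell)$. Let $\tilde Z$ be obtained from $Z$ by imposing presence at the primes of $\mathcal T_i'$. Then
$$ZZ^*=\sum_{p,\ell}Z_{p,\ell}Z_{p,\ell}^*,\qquad\tilde Z\tilde Z^*=\sum_pZ_{p,\ell_p}Z_{p,\ell_p}^*.$$
We bound the terms from the exceptional primes trivially. Outside an event of probability $U^{O(1)}2^{-L^2}$, we obtain
$$\|\tilde Z\|^2\le\frac6{P_i}\|Z\|^2+2L^2\max_{p,\ell}\|Z_{p,\ell}\|^2.\tag{4.5}$$
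The same holds for rows and $\mathcal T_i$.

List the $2r$ disjoint sets $\mathcal T_i,\mathcal T_i'$ in some order. For $0\le s\le2r$, define $M_s$ as follows. Impose presence on $Y$ for the first $s$ sets, and prescribe labels for some of the remaining sets. Divide the squared norm of the resulting matrix by the scales $P_i$ of the remaining unlabelled sets. Let $M_s$ be the maximum of this quantity over all choices.

Then $M_0\ll\mathcal K$ by (4.4), and $M_{2r}=\|X\|^2$. Condition on the lines for the first $s-1$ sets, and apply (4.5) to each of the $U^{O(1)}$ relevant submatrices. This gives $M_s\le3L^2M_{s-1}$ outside an event of probability $U^{O(1)}2^{-L^2}$. The proposition follows. ∎

## 5. Proof of (3.3)

### 5.1 The arithmetic matrix

There are $\ll Mx^{-\delta/2+o(1)}$ integers $m\le4M$ with $(m,h)>x^{\delta/2}$. Removing them from $\alpha_1$ changes $\mathcal S(\nu)$ by $O(x^{1-\delta/3})$, so we remove them.

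A *state* is a tuple $\sigma=(W,\mathbf p,m,n)$ with $W\in\mathcal W$, $M<m\le4M$, $(m,h)\le x^{\delta/2}$ and $n\sim N$. It is a row if $\mathbf p\in\mathcal T$ and a column if $\mathbf p\in\mathcal T'$. There are $O(\Sigma)$ states, where $\Sigma=Ax\,\#\mathcal D$. Put
$$g_\sigma=W\mathbf pm\asymp UM,\qquad\mathbf v_\sigma=(g_\sigma,n),\qquad F(\sigma)=\alpha_1(m)\overline{\beta(n)}.$$
Define $\mathbf X(\sigma,\sigma')$ by (4.2), with $\det(\mathbf v_\sigma,\mathbf v_{\sigma'})/h$ in place of $\det(v,v')$.

Writing $u=mn'$ and $u'=m'n$, we have $\det(\mathbf v_\sigma,\mathbf v_{\sigma'})=D(au-a'u')$. By the definition of $\omega$,
$$\#\mathcal D\cdot\mathcal S(\nu)=\sum_{\sigma,\sigma'}\mathbf X(\sigma,\sigma')F(\sigma)\overline{F(\sigma')}.\tag{5.1}$$

In a nonzero term, $t=\det(\mathbf v_\sigma,\mathbf v_{\sigma'})/(hD)$ is an integer of size $O(A)$. If one of the two vectors is imprimitive, the support of $\beta$ shows that a prime $p>z$ divides $t$, so $t=0$. Since $a\ne a'$, only $\kappa$ contributes when $t=0$. By (3.1), these terms total $\ll x\Delta^{17}\#\mathcal D\le\Sigma/\Delta$. So we keep only the states with $(n,g_\sigma)=1$.

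By (3.1) again,
$$\sum|\mathbf X(\sigma,\sigma')|\,|F(\sigma)F(\sigma')|^2\ll\Sigma\Delta^9.$$
Hence, by Cauchy–Schwarz, deleting from (5.1) any set of entries with
$$\sum|\mathbf X(\sigma,\sigma')|\ll\Sigma\Delta^{-11}\tag{5.2}$$
costs $O(\Sigma/\Delta)$.

### 5.2 Coordinates and equidistribution

For a state $\sigma$ write $g=g_\sigma$, and define $b\in[0,g)$ by $bn\equiv-h\pmod g$. Put
$$\mathbf w_\sigma=\big(b,(bn+h)/g\big),\qquad\vartheta_\sigma=b/g.$$
Then $\det(\mathbf v_\sigma,\mathbf w_\sigma)=h$. So $\mathbf v_\sigma,\mathbf w_\sigma$ form a basis of
$$\mathcal H_\sigma=\{\mathbf w\in\mathbb Z^2:h\mid\det(\mathbf v_\sigma,\mathbf w)\}=\mathbb Z\mathbf v_\sigma+h\mathbb Z^2,$$
a lattice of index $|h|$. Note that any common prime factor of $g$ and $b$ divides $h$.

**Lemma 8.** *Fix $W,\mathbf p,m$, and let $N_g$ be the number of $n\sim N$ coprime to $g$. Let $I\subset[0,1)$ be an interval and let $(q,g)=1$. The number of these $n$ for which $\vartheta_\sigma\in I$ and $b$ lies in a given class modulo $q$ is*
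$$N_g|I|/q+O(Nx^{-\delta/3}).$$

*Proof.* The admissible $b$ form a progression with difference $q$ and length $|I|g/q+O(1)$. Expand its indicator in additive characters modulo $g$. The zero frequency gives the main term, and the coefficient at $i\not\equiv0$ is $\ll(g\|iq/g\|_{\mathbb R/\mathbb Z})^{-1}$. By Weil's bound and completion,
$$\sum_{n\sim N,\ (n,g)=1}\mathrm e(ih\bar n/g)\ll g^{o(1)}(ih,g)\,(N/g+g^{1/2}).$$
The total error is therefore $\ll x^{o(1)}(h,g)(N/g+g^{1/2})$. Finally, $(h,g)=(h,m)\le x^{\delta/2}$ and $x^\delta\ll g\le x^{0.52}$. ∎

### 5.3 Irregular states

Call $\sigma$ *irregular* if
$$\|i\vartheta_\sigma\|_{\mathbb R/\mathbb Z}\le LP^{-3/4}\quad\text{for some }i\in\mathcal E(W)\text{ with }0<|i|\le LUP^{-3/4}.$$
There are $\ll\Delta^4+\mathcal KLAP^{-3/4}$ such integers $i$. So this condition confines $\vartheta_\sigma$ to a union of $U^{O(1)}$ intervals of total length at most $P^{-1/3}$.

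We bound the entries in irregular rows. Fix $W,\mathbf p,m,W',\mathbf p'$ and $t$. Then $\mathbf v_{\sigma'}=s\mathbf v_\sigma+Dt\,\mathbf w_\sigma$ for an integer $s$. Comparing first coordinates gives
$$|s+Dt\vartheta_\sigma|\ll1,\qquad\mathbf p'\mid gs+Dtb.$$
Let $p$ divide $\mathbf p'$ but not $t$. If $p\mid g$, the second condition is impossible. Otherwise it fixes $b$ modulo $p$.

Apply Lemma 8 for each $s\ll U$, noting that each value of $\vartheta_\sigma$ allows $O(1)$ values of $s$. The number of pairs $(n,\sigma')$ with $\sigma$ irregular is then $\ll NP^{-4/3}(t,\mathbf p')$.

Since $(a-a',\mathbf p')=1$, we have $\sum_t|\nu(t-a+a')|\,(t,\mathbf p')\ll\Delta^{16}$. Summing over the other variables, the irregular rows have total absolute mass $\ll\Sigma\Delta^{18}P^{-1/3}$. The same holds for columns. By (5.2) we may delete all irregular states.

### 5.4 Blocks

Suppose $\mathbf X(\sigma,\sigma')\ne0$. Then $\mathbf v_{\sigma'}\in\mathcal H_\sigma$, so $\mathcal H_{\sigma'}=\mathcal H_\sigma$. Also the slopes $n/g_\sigma$ and $n'/g_{\sigma'}$ differ by at most a fixed number $\varphi\asymp|h|/(UM^2)$.

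Partition the states into cells according to $\mathcal H_\sigma$ and the integer part of $n/(\varphi g_\sigma)$. A *block* consists of the rows of one cell, together with the columns of that cell and of the two adjacent cells with the same lattice. Each nonzero entry lies in exactly one block, and each column in at most three.

Choose a row $\sigma_0$ of each block as its *root*, with data $g_0,b_0,\vartheta_0$. For a state $\sigma$ of the block, let $v=(v_1,v_2)$ be the coordinates of $\mathbf v_\sigma$ in the basis $\mathbf v_{\sigma_0},\mathbf w_{\sigma_0}$. Then $v$ is primitive and
$$g_\sigma=g_0v_1+b_0v_2,\qquad v_2\ll U,\qquad\det(\mathbf v_\sigma,\mathbf v_{\sigma'})=h\det(v,v').$$
Put $\vartheta^*=\lfloor U\vartheta_0\rfloor/U$. For a large constant $C_2$, define
$$\|v\|=C_2^{-1}\max\big(|v_2|/U,\ |v_1+\vartheta^*v_2|\big),\qquad\ell_p=\{v:g_0v_1+b_0v_2\equiv0\ (p)\}.$$
The unit ball has area $\asymp U$, and $\ell_p$ is a line because $p\nmid h$. Every state of the block has $\|v\|\le1$ and satisfies the presence conditions.

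Each such $(v,W)$ is regular in the sense of §4.2. Indeed, suppose that $w\ne0$, $\|w\|\le P^{-3/4}$ and $i=\det(v,w)\in\mathcal E(W)$. Then $i\ll UP^{-3/4}$. The lattice vector with coordinates $w$ equals $s\mathbf v_\sigma+i\mathbf w_\sigma$ for an integer $s$. Its first coordinate is
$$g_\sigma(s+i\vartheta_\sigma)=g_0(w_1+\vartheta_0w_2)\ll g_\sigma P^{-3/4}.$$
If $i=0$, this forces $s=0$ and hence $w=0$. If $i\ne0$, it makes $\sigma$ irregular. Both are excluded.

Thus each block is a submatrix of the matrix $X=X(\sigma_0)$ of §4.2 formed with this norm and these lines. This matrix is defined for every row $\sigma_0$. Call $\sigma_0$ *bad* if $\|X(\sigma_0)\|>2\mathcal B$.

### 5.5 Bad roots are rare

Fix $W_0,\mathbf p_0,m_0$ and $\vartheta^*$. Put $R=\lceil L^{1/2+\varepsilon/2}\rceil$ and $\Phi=\operatorname{tr}(XX^*)^R$, so that
$$\|X\|^{2R}\le\Phi\le U^{O(1)}\|X\|^{2R}.$$

Expand $\Phi$ over the closed walks of length $2R$ in the full matrix (4.2). Their total absolute weight is at most $U^{O(1)}A^{O(R)}=x^{o(1)}$. This uses the bound $\log A\le L^{1/2-\varepsilon}$.

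A walk contributes when all its states are present. For $p\mid g_0$, the line $\ell_p$ is $\{v_2\equiv0\}$, independently of $b_0$. So the presence of a walk is either impossible or equivalent to a congruence on $b_0$ to a modulus coprime to $g_0$. Applying Lemma 8 to each walk gives
$$\sum_{n_0:\ \vartheta^*\le\vartheta_0<\vartheta^*+1/U}\Phi\ \ll\ N\,\mathbb E\Phi+Nx^{-\delta/4}.$$
In the expectation, the residues $b_0\bmod p$ for $p\nmid g_0$ are independent and uniform.

Since $g_0$ has at most $2L$ prime factors, Proposition 7 applies. As $\Phi\le x^{o(1)}$ always, it gives $\mathbb E\Phi\ll U^{O(1)}\mathcal B^{2R}$. Hence there are at most $\Sigma U^{O(1)}4^{-R}$ bad rows.

Each block has $U^{O(1)}$ entries, all bounded, and $U=2^{o(R)}$. By (5.2) we may therefore delete all blocks with a bad root. The remaining blocks contribute to (5.1) at most
$$\ll\mathcal B\sum_\sigma|F(\sigma)|^2\ll\mathcal B\,\#\mathcal W\,PxL^{O(1)}\ll\Sigma L^{2r+O(1)}\Big(\frac{\sqrt{K+1}\,\log L}K\Big)^j,$$
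by (4.1). This proves (3.3).

## 6. Proof of (3.4)

Write $\sum_{q\le Q}c_q(n)=\sum_{q_0\le Q}b_{q_0}\mathbf 1_{q_0\mid n}$, where $|b_{q_0}|\le Q$. Fix $d,d',q_0$. Split $a$ and $a'$ into residue classes modulo $q_0$ and into intervals of length $H\Delta^{-20}$.

On each piece, replace $a'-a$ in the kernel by one of the values that it takes there. By (3.1), the total error is $\ll Ax\Delta^{-11}$. The pieces, counted with the weights $|b_{q_0}|$, number $O(\Delta^{74})$.

Put $H_1=H|h|$ and $q_1=q_0|h|$. We have
$$\Big(1-\frac{|n-n'|}{H_1}\Big)_+=\frac1{H_1}\int\mathbf 1_{n,n'\in(Y,Y+H_1]}\,dY.$$
By Cauchy–Schwarz, each piece is at most the geometric mean of two quantities of the form
$$\mathcal I=\frac1{HH_1}\sum_{b\bmod q_1}\int_{\mathbb R}\Big|\sum_{\substack{Y<n\le Y+H_1\\n\equiv b\ (q_1)}}\Psi(n)\Big|^2dY,\qquad\Psi(n)=\sum_{d\mathbf pu=n}\gamma'_{\mathbf p}f(u).$$
Here $d$ is fixed, and $\gamma'$ is bounded by $1$ and supported on $\mathcal T$ or $\mathcal T'$. It suffices to prove that $\mathcal I\ll Ax\Delta^{-75}$.

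The function $\Psi$ is supported on $n\asymp X_1=AMN$. Put $T=X_1/H_1$. Then $T\ge\Delta^7$ and $q_1T\ll x\Delta^{12}$.

Group the classes $b$ according to $g=(b,q_1)$, and expand in characters modulo $q_1/g$. Then apply the standard Parseval bound (see [SV] and [MR, Lemma 14])
$$\int\Big|\sum_{Y<n\le Y+H_1}b_n\Big|^2dY\ll X_1H_1^2\int\Big|\sum b_nn^{-1-it}\Big|^2\min(1,T^2/t^2)\,dt.$$
The supports of $\gamma',\alpha,\beta$ are coprime to $q_1$, so the Dirichlet polynomial factors. We get
$$\mathcal I\ll AxL\sum_{g\mid q_1}g\sum_{\chi\bmod q_1/g}\int|\hat\gamma\,\Xi_g\,\hat\alpha\,\hat\beta|^2\min(1,T^2/t^2)\,dt.\tag{6.1}$$
Here $\hat\alpha=\sum\alpha(n)\chi(n)n^{-1-it}$. The polynomials $\hat\beta$ and $\hat\gamma$ are formed in the same way from $\beta$ and $\gamma'$, and
$$\Xi_g=\sum_{s:\ g\mid ds}\xi(s)\chi(ds/g)(ds)^{-1-it}\ll(\tau(g)L)^{O(1)}/g.$$

For $T'\ge T$, the mean value theorem for characters and $t$ [IK, Ch. 9] gives
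$$\sum_{g\mid q_1}g\sum_\chi\int_{|t|\le T'}|\Xi_g\hat\alpha\hat\beta|^2dt\ll\sum_u(q_1T'+du)\frac{|f(u)|^2}{(du)^2}\ll\Delta^{12}\,\frac{T'}T.$$
Hence the parts of (6.1) with $|t|>T\Delta^{100}$ or $|\hat\gamma|<\Delta^{-100}$ contribute $\ll Ax\Delta^{-87}$.

For each $g$, the remaining sum and integral are bounded by $O(\sup|\Xi_g|^2)$ times a sum $\sum_{\mathcal Z}|\hat\alpha\hat\beta|^2$. Here $\mathcal Z$ is a set of pairs $(\chi,t)$, one-separated in $t$ for each $\chi$, on which $|t|\le T\Delta^{100}$ and $|\hat\gamma|\ge\Delta^{-100}$.

Put $k_1=\lceil2L/\log P\rceil$. An integer has at most $(k_1!)^r\le\Delta^{k_1}$ representations as an ordered product of $k_1$ elements of the support of $\gamma'$. Since $P^{k_1}\ge x^2$, the discrete mean value theorem gives $\sum_{\mathcal Z}|\hat\gamma|^{2k_1}\ll\Delta^{3k_1}$. For large $G$ it follows that
$$\#\mathcal Z\ll\Delta^{203k_1}\le x^{609/G}\le x^{\delta/200}.$$

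Let $Y\gg x^\delta$ be the length of $\alpha$ or $\beta$. For two points of $\mathcal Z$, Mellin inversion and (F4) give
$$\sum_ne^{-n/Y}\chi\overline{\chi'}(n)\,n^{i(t'-t)}\ll\mathbf 1_{\chi=\chi'}Ye^{-|t-t'|}+Y^{0.99}x^{o(1)}.$$
The sum of this over $(\chi',t')\in\mathcal Z$ is $O(Y)$. By duality (the Halász–Montgomery inequality), both $\sum_{\mathcal Z}|\hat\alpha|^2$ and $\sum_{\mathcal Z}|\hat\beta|^2$ are $\ll L^{O(1)}$.

By Lemma 5, one of $\hat\alpha,\hat\beta$ is $O(z^{-c})$ throughout $\mathcal Z$. So this part of (6.1) is $\ll Axz^{-c}$. This proves (3.4), and with it Theorem 4. ∎

## 7. Proof of Theorem 1 and Corollary 2

**Proposition 9.** *Fix $\eta,B>0$. There is $C$ with the following property. Let $L^C\le A_0\le\frac12\exp(L^{1/2-\varepsilon})$ and $|b_q|\le L^B$. Then all but a proportion $\eta$ of the $a\sim A_0$ coprime to $h$ satisfy*
$$\Big|\sum_{|q|\le x/A_0}b_qE_\Lambda(aq+h)\Big|\le\frac x{A_0L^B}.\tag{7.1}$$

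*Proof.* It suffices to obtain an exceptional proportion $O(\eta)$. We first show that most $a$ have the shape required by Theorem 4, apart from a small factor.

Let $h_0$ be the product of the primes $p\le L^2$ dividing $h$. Choose $a\sim A_0$ uniformly among the integers coprime to $h_0$, of which there are $\gg A_0/\log L$. With probability $1-o(1)$, $a$ is coprime to $h$ and has no repeated prime factor exceeding $L^2$.

Put $Y=A_0^{1/u}$ for a large constant $u=u(\eta)$. We compare the $Y$-smooth part of $a$ with the random integer
$$\prod_{p\le Y,\ p\nmid h_0}p^{e_p},\qquad e_p\text{ independent},\quad\mathbb P(e_p=i)=(1-1/p)p^{-i}.$$
The fundamental lemma evaluates the probability of each value up to $A_0^{1/2}$ with relative error $O(1/u)$. Larger values have model probability $O(1/u)$, by Markov's inequality. So the total variation distance is at most $\eta$, and we may compute in the model.

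Let $G_1\ge G+10$ be a large integer. Call $y$ a *gap* if the $y$-smooth part of $a$ is at most $y^{1/G_1}$. Given $w\ge L^2$, put $y_i=w^{G_1^{2i}}$ for $0\le i\le G_1^3$. Write the last of these as $w^T$, and assume $w^T\le Y$.

The intervals $(y_i,y_{i+1}]$ are free of prime factors independently, each with probability $\gg G_1^{-2}$. By Rankin's method, the $y_i$-smooth part exceeds $y_i^{G_1}$ with probability $\ll e^{-G_1}$. If the $i$-th interval is free and this last event fails, then $y_{i+1}$ is a gap. So some $y_{i+1}$ is a gap, except with probability
$$\ll e^{-cG_1}+G_1^3e^{-G_1}.$$
This is at most $\eta$ for large $G_1$.

Apply this twice, with $w=Y^{1/T}$ and with $w=L^{B'}$, where $B'$ is a constant chosen below. For large $C$ we obtain gaps $y\le L^{B'T}$ and $y'\ge Y^{1/T}>y$. Write $a=a_0d\mathbf p$, where the prime factors of the three parts lie in $[2,y]$, $(y,y']$ and $(y',\infty)$. Then:

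- $a_0\le y^{1/10}$.
- $\mathbf p$ has $r$ prime factors, where $1\le r\le r_0=uT+1$.
- The dyadic scales of $d$ and of the primes of $\mathbf p$ satisfy $P_i\ge\Delta^G$.

Take $B'=3(B+r_0+C_1+3)+3B$, and choose $J\ge r_0+3$ with $\varepsilon J/3\ge2r_0+B'T$. The sum of $1/p$ over $L^{B'T}<p\le Y^{1/T}$ tends to infinity with $C$. So for large $C$, Chebyshev's inequality shows that $d$ has $j\ge J$ prime factors, except with probability $O(\eta)$.

Fix one such factorization for each non-exceptional $a$. Group these $a$ according to $y,a_0,r,j,\Delta$ and the $P_i$. For each of the $O(1)$ values of $y$ there are $\ll y^{1/10}L^{r_0+2}$ groups.

Within a group, choose $\gamma_{d\mathbf p}$ to remove the absolute value in (7.1). Apply Cauchy–Schwarz and Theorem 4, with $a_0q$ as the outer variable. The sum of the left side of (7.1) over the group is
$$\ll L^B(x/A_0)^{1/2}(A_0xL^{C_1}/y)^{1/2}.$$
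Since $y\ge L^{B'}$, the total over all groups is $\ll xL^{-B-1}$. So (7.1) fails for only $O(A_0/L)$ further values of $a$. ∎

**Proof of Theorem 1.** Apply Proposition 9 with $A_0=A$, with a smaller $\varepsilon$, and with $B\ge m+1$. The functions $\Lambda$ and $\mathbf 1_z\Lambda$ differ only at powers of primes $p\le z$, which contribute $x^{o(1)}$.

For (a), take $x=h=N$ and $b_q=\Lambda(-q)$. For almost all $a$, this replaces $\Lambda(N-an)$ by $\mathbf 1_z(N-an)/V$.

For (b), take $x=AN$. Make the same replacement for one form $a_in+h_i$ at a time, fixing the other coefficients and putting the other factors into $b_q$. The exceptional proportions add, so we use $\eta/(2m)$ in place of $\eta$. We also discard the tuples in which two of the $a_i$ are equal, so that no two forms are proportional. The range $n\le N/A$, where a form might be nonpositive, is negligible.

It remains to evaluate $V^{-m}\sum_{n<X}\Lambda(n)\prod_i\mathbf 1_z(\phi_i(n))$, where the $\phi_i$ are the replaced forms. Here $X=N$ in (b), while $X=N/a$ and $m=1$ in (a). For each $p\le z$ we are sifting $\nu_p-1$ of the $p-1$ reduced classes. The fundamental lemma and the Bombieri–Vinogradov theorem give
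$$X\prod_{p\le z}\Big(1-\frac{\nu_p}p\Big)\Big(1-\frac1p\Big)^{-m-1}+O(XL^{-B}).\tag{7.2}$$
For $p>z$ the Euler factors are $1+O(p^{-2})$, apart from $O(L)$ factors that are $1+O(1/p)$. So the product may be completed to $\mathfrak S$. ∎

**Proof of Corollary 2.** In Theorem 1(a), $\mathfrak S\gg1$ whenever $(a,N)=1$ and $aN$ is even. For large $C$, the sieve shows that $aN$ is even for more than a third of the $a\sim A$ coprime to $N$. Proper prime powers contribute $N^{1/2+o(1)}$. Taking $\eta=1/3$ proves the first claim.

For the second, apply Theorem 4 with $f=E_\Lambda$, $x=h=N$, $r=1$, $\gamma=1$ and $y=L^{C_1+10}$. For every fixed $j$ above an absolute constant, its bound is $O(ANL^{-10})$.

Choose $\Delta$ to be the most populated dyadic scale for products of $j$ distinct primes $p\sim y$ not dividing $N$, and put $P_1=\Delta^G$. Then $\#\mathcal A\ge A/L$. By Cauchy–Schwarz and (7.2),
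$$\sum_{a\in\mathcal A}\sum_n\Lambda(n)\Lambda(N-an)\gg N/L.$$
So $N=p+ap'$, where $ap'$ has exactly $j+2$ prime factors. ∎

## 8. Proof of Theorem 3

Write $n'=h\pm n$, so that both sums run over an interval of $n$. After doubling $x$ in the first sum, or taking $x=h=N$ in the second, we have $1\le n,n'\le x$. Put
$$d_k^\sharp(n)=d_k(s(n))\,\rho_k\big(\log(n/s(n))\big),\qquad f_k=d_k-d_k^\sharp.$$
Then $f_k=\xi*E_k$, where $\xi$ is $d_k$ restricted to smooth integers. We expand $d_k(n)d_l(n')$ into four terms.

**The main term.** Use (F2) to restrict both smooth parts to at most $x^{1/100}$. Apply (F3) with partial summation, and then remove the restriction. With $t'=h\pm t$, this gives
$$\sum_nd_k^\sharp(n)d_l^\sharp(n')=\int\mathbb E\Big[d_k(\mathbf s_1)d_l(\mathbf s_2)\,\rho_k\Big(\log\frac t{\mathbf s_1}\Big)\rho_l\Big(\log\frac{t'}{\mathbf s_2}\Big)\Big]dt+O(xz^{-c}).$$
Insert the residues defining $\rho_k$ and $\rho_l$. The integrand becomes $P_h(\log t,\log t')$ with its Euler product restricted to $p\le z$.

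Take the residues on $|u|=|v|=1/L$. For $p\nmid h$, direct calculation gives
$$\sigma_p=1-\Big(1-\frac{(1-p^{-1-u})^k}{1-1/p}\Big)\Big(1-\frac{(1-p^{-1-v})^l}{1-1/p}\Big)=1+O(p^{-3/2}).$$
For $p\mid h$ we have $\sigma_p=1+O(1/p)$. So completing the product costs $O(xz^{-c})$.

**The cross terms.** By Möbius inversion,
$$d_k^\sharp(n)=\sum_{i<k}(\log n)^i\sum_{w\mid n}\xi_i(w),$$
where the $\xi_i$ are divisor-bounded and supported on smooth integers.

In $\sum d_k^\sharp(n)f_l(n')$, restrict $w$ and $s(n')$ to be at most $Z=\exp(L^{1/2-\varepsilon/4})$. By (F2) and Cauchy–Schwarz, this costs $O(x\exp(-cL^{\varepsilon/4}))$.

For fixed $w$ and $s(n')$, we are left with a sum of $E_l$ over a progression to a smooth modulus, with a monotone weight. A non-reduced class contains no rough integers. A reduced class contributes $O(xe^{-c\sqrt L})$, by Lemma 5. The total is $\ll Z^3xe^{-c\sqrt L}$, which is negligible. The other cross term is symmetric.

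**The term $\sum f_k(n)f_l(n')$.** Let $J$ be a large constant and $T$ a much larger one. Put
$$y_i=\exp\big(L^{\varepsilon+i(1/2-3\varepsilon)/T}\big),\qquad0\le i\le T.$$
Call the intervals $(y_{i-1},y_i]$ *bands*, and let $\omega_i(n)$ count the prime factors of $n$ in band $i$. Call $n$ *typical* if at least $J+2$ bands are occupied. This depends only on $s(n)$. We distinguish three cases.

*Case 1: $n$ is typical.* Fix the first occupied bands $i_1<\dots<i_{J+2}$, and mark all of these except $i_{J+1}$. Let $a$ run over products of one prime not dividing $h$ from each marked band. Define
$$b_q=k^{J+1}f_k(q)\prod_{i\text{ marked}}\frac1{1+\omega_i(q)}$$
if $q$ occupies band $i_{J+1}$ and no other unmarked band below $i_{J+2}$. Otherwise put $b_q=0$.

The restriction of $f_k(n)$ to this pattern equals $\sum_{aq=n}b_q$, unless some prime $p>y_0$ satisfies $p^2\mid n$ or $p\mid(n,h)$. There are $O(xL/y_0)$ such $n$, and their contribution is negligible.

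Split $a$ into intervals with endpoint ratio $1+L^{-B}$, and replace the range condition on $aq$ by a condition on $q$. For a suitable $B=B(k,l)$, this costs $O(xL^{-10})$.

Write $a=dp_1$, with $p_1$ from the highest marked band, and split $d$ and $p_1$ dyadically. The unmarked band $i_{J+1}$ ensures that $P_1\ge\Delta^G$. Now apply Cauchy–Schwarz in $q$, followed by Theorem 4 for $f_l$ with $r=1$, $j=J$ and $y=y_0$. Case 1 contributes $O(xL^{-10})$, provided $J$ is large in terms of $k,l,\varepsilon$. This choice of $J$ does not depend on $T$.

*Case 2: $n$ is atypical and $n'$ is typical.* The restriction of $f_k$ to atypical integers again has the form $\xi*E_k$ with $|\xi|\le d_k$. So the argument of Case 1 applies with $n$ and $n'$ interchanged.

*Case 3: both are atypical.* We use Henriot's bound [H]. For multiplicative functions $0\le F_1\le d_k$ and $0\le F_2\le d_l$, it gives, uniformly in $h$,
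$$\sum_nF_1(n)F_2(n')\ll x(\log L)^{O(1)}\prod_{p\le x}\Big(1+\frac{F_1(p)-1}p\Big)\Big(1+\frac{F_2(p)-1}p\Big).$$
We have $|f_k(n)|\ll d_k(n)+(VL)^{k-1}d_k(s(n))$, and each of these two majorants contributes a factor $L^{k-1}$.

An atypical integer avoids some set of $T-J-1$ bands. Imposing this on $n$ gains a factor
$$L^{-k(1/2-3\varepsilon)(1-(J+1)/T)}\le L^{-k(1/2-4\varepsilon)}$$
for large $T$, and similarly for $n'$. So Case 3 contributes
$$\ll xL^{\frac{k+l}2-2+5(k+l)\varepsilon}.$$
Since $\varepsilon$ is arbitrary, both divisor formulae follow.

**The functions $\mu$ and $\lambda$.** Let $\xi$ be the restriction of $\mu$ or $\lambda$ to smooth integers. Then $\xi*E_\mu$ equals $\mu$ in the first case. In the second case it equals $\lambda$ outside a set of $O(x/z)$ integers. There is no main term and there are no cross terms.

Cases 1 and 2 apply with $(-1)^{J+1}$ in place of $k^{J+1}$. Case 3 applies with $k=l=1$, and gives $O(xL^{-1+10\varepsilon})$. ∎
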